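\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{{\mathbb R^n}}
\newcommand{\M}{\mathfrak M}
\newcommand{\Sm}{{\mathbb S^{m}}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Endpoint $L^p$ bounds for Stein's spherical maximal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M^\alpha$ be Stein's spherical maximal operator of complex order $\alpha$ on $\Rn$. We prove that $\M^\alpha$ is bounded on $L^p$ at the critical order $\RE\alpha=-(n-1)/p$ when $n=2$, $p>4$, and when $n\ge3$, $p>2(n+1)/(n-1)$. Given the recently announced local smoothing and square function estimates for the cone, the proof covers all $p>2n/(n-1)$. It then shows that, for $2\le p<\infty$, $\M^\alpha$ is bounded on $L^p$ if and only if $\RE\alpha>1/p-(n-1)/2$ and $\RE\alpha\ge-(n-1)/p$. We also obtain endpoint local smoothing estimates. The main new tool is a tangency bound for spheres, proved by an entropy argument.
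\end{abstract}

\maketitle

\section{Introduction}

Stein \cite{St} proved his spherical maximal theorem by placing the spherical means in the analytic family
\[
\M^\alpha_tf(x)=\frac1{\Gamma(\alpha)}\int_{|y|\le1}(1-|y|^2)^{\alpha-1}f(x-ty)\,dy .
\]
The integral converges for $\RE\alpha>0$ and continues to all $\alpha\in\mathbb C$; at $\alpha=0$ it is a multiple of the spherical mean. For $\M^\alpha f=\sup_{t>0}|\M^\alpha_tf|$ he obtained
\begin{equation}\label{max}
\|\M^\alpha f\|_{L^p(\Rn)}\le C\|f\|_{L^p(\Rn)}
\end{equation}
when $1<p\le2$ and $\RE\alpha>1-n+n/p$, which is optimal, and when $p\ge2$ and $\RE\alpha>(2-n)/p$.

The range for $p>2$ was enlarged by Bourgain \cite{Bo}, by Mockenhaupt, Seeger and Sogge \cite{MSS}, and by Miao, Yang and Zheng \cite{MYZ}. Liu, Shen, Song and Yan \cite[Theorem 1.1]{LSSY} showed that \eqref{max} with $p\ge2$ forces
\begin{equation}\label{nec}
\RE\alpha\ge\max\Big\{\frac1p-\frac{n-1}2,\ -\frac{n-1}p\Big\},
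\end{equation}
and that strict inequality is sufficient when $n=2$. Write
\[
p_n=\frac{2n}{n-1},\qquad q_n=\frac{2(n+1)}{n-1}.
\]
For radial functions and real $\alpha$, Nowak, Roncal and Szarek \cite{NRS} found that equality in \eqref{nec} is allowed exactly when $p>p_n$. They conjectured the same for general functions \cite[Conjecture 1.7]{NRS}.

Progress on \eqref{max} has come from estimates for $U(t)=e^{it\sqrt{-\Delta}}$. The first is Sogge's local smoothing estimate: for every $\eps>0$,
\begin{equation}\label{LS}
\|U(t)f\|_{L^{p_n}(\Rn\times[1,2])}\le C_\eps\|f\|_{W^{\eps,p_n}(\Rn)}.
\end{equation}
For the second, let $L\ge2$, let $\{\om_\theta\}\subset\mathbb S^{n-1}$ be $L^{-1/2}$-separated, and let $F_\theta$ be functions on $\R^{n+1}$ with spectra in
\[
\big\{(\xi,\tau):\ \tfrac14\le|\xi|\le4,\ |\xi/|\xi|-\om_\theta|\le CL^{-1/2},\ |\tau-|\xi||\le CL^{-1}\big\}.
\]
The square function estimate for the cone is
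\begin{equation}\label{SF}
\Big\|\sum_\theta F_\theta\Big\|_{p_n}\le C_\eps L^\eps\Big\|\Big(\sum_\theta|F_\theta|^2\Big)^{1/2}\Big\|_{p_n}.
\end{equation}
For $n=2$, both \eqref{LS} and \eqref{SF} are theorems of Guth, Wang and Zhang \cite{GWZ}. In every dimension Bourgain and Demeter \cite{BD} proved
\begin{equation}\label{Dec}
\Big\|\sum_\theta F_\theta\Big\|_{q_n}\le C_\eps L^\eps\Big(\sum_\theta\|F_\theta\|_{q_n}^2\Big)^{1/2}.
\end{equation}
For $n\ge3$, a proof of \eqref{LS} is given in a recent manuscript of OpenAI \cite{OAI} (see also \cite{Wa}), and Temur \cite[Theorem 1]{Te} deduces \eqref{SF} from the constructions there.

By \cite[Proposition 4.1]{LSSY}, the estimate \eqref{LS} gives \eqref{max} whenever \eqref{nec} is strict. It does not reach the boundary, which remained open; see Roncal's survey \cite{Ro}. The closest endpoint results come from the work of Heo, Nazarov and Seeger \cite{HNS}, who proved local smoothing without loss for $n\ge4$ and $p>2(n-1)/(n-3)$. Related maximal estimates are in \cite{Kim,LRS}, and Cladek \cite{Cl} has partial results on radial multipliers for $n=3,4$. Our main theorem decides the boundary cases.

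\begin{theorem}\label{main}
Let $n\ge2$, $2\le p<\infty$ and $\alpha\in\mathbb C$.
\begin{enumerate}
\item[(i)] If \eqref{max} holds, then
\begin{equation}\label{cond}
\RE\alpha>\frac1p-\frac{n-1}2\qquad\text{and}\qquad\RE\alpha\ge-\frac{n-1}p .
\end{equation}
\item[(ii)] If $n=2$, or if $p>q_n$, then \eqref{cond} implies \eqref{max}.
\item[(iii)] In every dimension in which \eqref{LS} and \eqref{SF} hold, \eqref{cond} implies \eqref{max} for all $2\le p<\infty$.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) use only published results. By \cite{OAI,Te}, part (iii) applies in all dimensions and completes the proof of the conjecture in \cite{NRS}. Those two manuscripts have not been refereed, and we use them only through \eqref{LS} and \eqref{SF}.

The next statement includes the exponent left undecided by \cite[Corollary 1.2]{LSSY}. It does not depend on \cite{OAI,Te}.

\begin{corollary}\label{wave}
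Let $n\ge4$, $2\le p<\infty$, and let $u$ solve $u_{tt}=\Delta u$ with $u(\cdot,0)=0$, $u_t(\cdot,0)=f$. The bound $\|\sup_{t>0}|u(\cdot,t)|/t\|_p\le C\|f\|_p$ holds if and only if $p\le2(n-1)/(n-3)$.
\end{corollary}

The method also removes the loss from the local smoothing estimate.

\begin{corollary}\label{endLS}
Let $p<\infty$. Suppose that $p>q_n$, or that $p>p_n$ and \eqref{LS}, \eqref{SF} hold (for example, $n=2$ and $p>4$). Then
\[
\|U(t)f\|_{L^p(\Rn\times[1,2])}\le C\|f\|_{W^{s,p}(\Rn)},\qquad s=\frac{n-1}2-\frac np .
\]
\end{corollary}

We outline the proof. As in Tao's $\eps$-removal argument \cite{Tao}, a weak type estimate at a small height $\lambda$ tolerates a loss $\lambda^{-\eps}$. So the known estimates can be used on time intervals whose length is a fixed power of $1/\lambda$. The difficulty is that one wave packet may be counted in many intervals. This happens when the spheres belonging to two points of the level set are tangent. The level set is essentially one-dimensional, and for $n\ge4$ counting pairs shows that tangencies are rare; this is the mechanism of \cite{HNS}. For $n=2$, Wolff's tangency bound \cite{W} just fails to give a gain, and the improvement in \cite{MO} concerns well-spaced circles. Proposition~\ref{tan} gives a power saving in all dimensions. Its proof combines entropy forms of the bilinear Kakeya inequality and of Marstrand's projection theorem over many scales, in the spirit of \cite{HS}.

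Section 2 contains the wave packet estimates, and Section 3 proves (i). The tangency bound is proved in Section 4 and applied in Section 5 to a single frequency. In Section 6 we sum over frequencies and obtain (ii), (iii) and the corollaries.

\section{Preliminary results}

Throughout, $m=n-1$, $\mathcal A=\{1/2\le|\xi|\le2\}$, and $N$ is an arbitrarily large number. An exponent $r$ is \emph{admissible} if $r=q_n$, or if $r=p_n$ and \eqref{LS}, \eqref{SF} hold.

We have $\M_t^\alpha=\sigma_\alpha(tD)$, where $\sigma_\alpha(\xi)=c_\alpha|\xi|^{1-n/2-\alpha}J_{n/2+\alpha-1}(|\xi|)$ is smooth on $\Rn$. Splitting the Bessel function into Hankel functions gives
\begin{equation}\label{hankel}
\sigma_\alpha(\xi)=e^{i|\xi|}a_+(|\xi|)+e^{-i|\xi|}a_-(|\xi|),\qquad|\xi|\ge1/4,
\end{equation}
with symbols $a_\pm$ of order $-m/2-\RE\alpha$. If $a$ is smooth and supported in $\mathcal A$, and $t\ge1$, then by stationary phase the kernel of $t^{-m/2}U(t)a(D)$ is
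\begin{equation}\label{shell}
O\big(t^{-m}(1+||x|-t|)^{-N}\big).
\end{equation}

We use a wave packet transform like that of Smith \cite{Sm}. Fix a smooth radial $\psi$, $0\le\psi\le1$, equal to $1$ on $\mathcal A$ and supported in $\{1/4<|\xi|<4\}$. Fix a real $\beta\in C_c^\infty(-1,1)$ with $\beta(0)=1$. For $L\ge1$ and $(x,\om)\in\Rn\times\Sm$ put
\[
\psi_{L,\om}(\xi)=\psi(\xi)\beta\big(L|\xi/|\xi|-\om|^2\big),\qquad W_Lf(x,\om)=\psi_{L,\om}(D)f(x).
\]
Let $d\nu_L=c_L\,dx\,d\om$, where $c_L^{-1}=\int\beta(L|e_1-\om|^2)^2d\om\approx L^{-m/2}$. We write $\|b\|$ for the norm in $L^2(\nu_L)$ when $L$ is clear. Then $W_L^*W_L=\psi(D)^2$. Thus $W_L$ and $W_L^*$ are $L^2$ contractions, and $W_L^*W_Lf=f$ if $f$ has spectrum in $\mathcal A$.

An \emph{$L$-symbol at $\om$} is a function $a$ supported in $\{1/4\le|\xi|\le4,\ |\xi/|\xi|-\om|\le CL^{-1/2}\}$ with $|(\om\cdot\nabla)^k\partial^\gamma a|\lesssim L^{|\gamma|/2}$ for all $k,\gamma$. An example is $\psi_{L,\om}$. For $|t|\le L$, integration by parts \cite[Chapter IX, \S4]{St1} gives
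\begin{equation}\label{ker}
\Big|\int e^{i(w\cdot\xi+t|\xi|)}a(\xi)\,d\xi\Big|\lesssim L^{-m/2}\big(1+|\om\cdot w+t|+L^{-1/2}|w+t\om|\big)^{-N}.
\end{equation}
For $|t|>L$ this holds with an extra power of $|t|/L$. In particular $\|W_Lf\|_\infty\lesssim\|f\|_\infty$.

Now let $a$ be an $L'$-symbol at $\om'$, with $1\le L'\le L$, and let $|t|\le L$. Since $a\psi_{L,\om}$ is an $L$-symbol at $\om$,
\begin{equation}\label{ker2}
|a(D)U(t)W_L^*b(y)|\lesssim\iint\limits_{|\om-\om'|\lesssim L'^{-1/2}}\frac{|b(x,\om)|\,dx\,d\om}{(1+|\om\cdot(x-y)-t|+L^{-1/2}|x-y-t\om|)^{N}},
\end{equation}
and therefore
\begin{equation}\label{sup}
\|a(D)U(t)W_L^*b\|_\infty\lesssim(L/L')^{m/2}\|b\|_\infty .
\end{equation}
For $K\ge1$ define
\[
P_{L,K}(y,t)=\{(x,\om):\ |\om\cdot(x-y)-t|\le K^2,\ |x-y-t\om|\le KL^{1/2}\}.
\]
Its $\nu_L$-measure is $O(K^{m+2}L^m)$. By \eqref{ker2} with $L'=1$,
\begin{equation}\label{tail}
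|a(D)U(t)W_L^*b(y)|\lesssim K^{-N}L^{m/2}\|b\|_\infty\qquad\text{if }b=0\text{ on }P_{L,K}(y,t).
\end{equation}

The next lemma is a local smoothing estimate that survives the deletion of arbitrary wave packets. It is the only place where \eqref{SF} and \eqref{Dec} are used. The proof applies \eqref{SF} at two scales, as in Carbery's note \cite{Ca}, and ends with C\'ordoba's $L^2$ argument \cite{Co}.

\begin{lemma}\label{local}
Let $r$ be admissible and $L\ge2$. If $r=q_n$, assume $|b|\le L^{-m/2}$. If $r=p_n$, assume $|b|\le|W_Lf|$ for some $f\in L^2$ with spectrum in $\mathcal A$ and $\|W_{L^2}f\|_\infty\le L^{-m}$. Then, for every $1$-separated set $E\subset\Rn\times[0,L]$,
\[
\sum_{(y,t)\in E}|U(t)W_L^*b(y)|^r\lesssim_\eps L^\eps\|b\|^2 .
\]
\end{lemma}

\begin{proof}
Put $v(y,t)=U(t)W_L^*b(y)$. In both cases $|b|\lesssim L^{-m/2}$, by \eqref{sup}. For $0\le t\le L$, the wave produced by the part of $b$ over a cube of side $L$ decays rapidly away from that cube. So we may assume that $b$ is supported in $|x|\le L$, and then $\|b\|\lesssim L^n$. Errors of size $O(L^{-N}\|b\|)$ in $L^r$ are now harmless. We therefore truncate Schwartz tails at $L^\eps$ times their natural scale, and write $\lessapprox$ for inequalities that hold up to such errors and a factor $L^{O(\eps)}$.

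Let $\phi$ be a Schwartz function with $|\phi|\ge1$ on $[-1,1]$ and $\widehat\phi$ compactly supported. As $\phi(t/L)v$ has bounded spectrum, the sum over $E$ is $\lesssim\|\phi(t/L)v\|_r^r$. Partition $\Sm$ into $O(L^{m/2})$ caps $\theta$ of diameter about $L^{-1/2}$, and let $v_\theta=U(t)W_L^*(b\one_{\om\in\theta})$.

Suppose $r=q_n$, so that $m(r-2)=4$. By \eqref{ker}, $|\phi(t/L)v_\theta|\lesssim L^{-m/2}$. Also $\sum_\theta\|v_\theta(\cdot,t)\|_2^2\le\|b\|^2$. Hence \eqref{Dec} and H\"older's inequality give
\[
\|\phi(t/L)v\|_r^r\lessapprox L\sum_\theta\|\phi(t/L)v_\theta\|_r^r\lesssim L\cdot L^{-2}\cdot L\|b\|^2 .
\]

Suppose now $r=p_n$, so that $m(r/2-1)=1$. For each $\theta$, tile $\Rn$ by plates of thickness $1$ and width $L^{1/2}$, normal to the center of $\theta$. Let $T$ range over the products of a plate with its cap, and let $(x_T,\om_T)$ be the center of $T$. Put $e_T=\|b\one_T\|^2$ and $v_T=U(t)W_L^*(b\one_T)$.

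For fixed $\theta$ and $|t|\le L^{1+\eps}$, the $v_T$ are concentrated on sets with overlap $L^{O(\eps)}$. So \eqref{SF} and Khintchine's inequality give
\[
\|\phi(t/L)v\|_r^r\lessapprox\Big\|\Big(\sum_T|v_T|^2\Big)^{1/2}\Big\|^r_{L^r(|t|\le L^2)}\approx\mathbb E\Big\|\sum_T\pm v_T\Big\|^r_{L^r(|t|\le L^2)}.
\]
Split $v_T=\sum_\sigma v_{T,\sigma}$ by a smooth angular partition of unity in frequency, at scale $1/L$. Applying \eqref{SF} at scale $L^2$, and Khintchine's inequality again, we get
\begin{equation}\label{twoscale}
\|\phi(t/L)v\|_r^r\lessapprox\Big\|\phi(t/L^2)\Big(\sum_{T,\sigma}|v_{T,\sigma}|^2\Big)^{1/2}\Big\|_r^r .
\end{equation}

We have $\int_T|b|\,d\nu_L\lesssim L^{m/4}e_T^{1/2}$. By \eqref{ker} at scale $L^2$, $|v_{T,\sigma}|^2\lesssim L^{-3m/2}e_T$. Moreover $v_{T,\sigma}(y,t)$ is negligible unless every $\om\in\sigma$ satisfies $|y+t\om|\lessapprox L$ and $(\om,y\cdot\om+t)\in T^*$, where
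\[
T^*=\{(\om,s):\ |\om-\om_T|\le CL^{-1/2},\ |s-\om\cdot x_T|\le L^{C\eps}\}.
\]
With $G=L^{-m/2}\sum_Te_T\one_{T^*}$ it follows that
\[
\sum_{T,\sigma}|v_{T,\sigma}(y,t)|^2\lessapprox\int_{|y+t\om|\lessapprox L}G(\om,y\cdot\om+t)\,d\om .
\]
The domain of integration has measure $\lessapprox(1+|t|/L)^{-m}$. By H\"older's inequality and integration in $y$, the right side of \eqref{twoscale} is
\[
\lessapprox\int_{|t|\lessapprox L^2}\frac{dt}{1+|t|/L}\ L^m\iint G^{r/2}\,d\om\,ds\lessapprox L^{m+1}\iint G^{r/2}.
\]
Now $\iint G\lessapprox L^{-m}\|b\|^2$ and $1<r/2\le2$. So it suffices to prove $\iint G^2\lessapprox L^{-m}\iint G$. This follows once we show, for each $T$, that
\begin{equation}\label{cordoba}
\sum_{T'}e_{T'}|T^*\cap T'^*|\lessapprox L^{-m/2}|T^*| .
\end{equation}

Group the $T'$ by the least dyadic $J\ge1$ for which the component of $w=x_{T'}-x_T$ orthogonal to $\om_T$ has length at most $JL^{1/2}$. Then $J\lesssim L^{1/2}$. On $T^*\cap T'^*$ we have $|\om\cdot w|\lessapprox1$. Thus $|T^*\cap T'^*|\lessapprox|T^*|/J$, and a nonempty intersection forces $|\om_T\cdot w|\lessapprox J$ and $|\om_{T'}-\om_T|\lesssim L^{-1/2}$. These tiles lie over $L^{O(\eps)}$ boxes $B$ of thickness $J$ and width $JL^{1/2}$, normal to $\om_T$.

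Let $|\om-\om_T|\lesssim L^{-1/2}$. Split $\psi_{L,\om}$ by angle into $O(J^m)$ symbols $a_i$ of scale $J^2L$. By \eqref{sup} and the hypothesis on $f$, $|a_i(D)f|\lesssim(J^2L)^{-m/2}$. After multiplication by a band-limited bump adapted to $B$, the functions $a_i(D)f$ have boundedly overlapping spectra. Hence
\[
\int_B|W_Lf(x,\om)|^2dx\lesssim J^m(J^2L)^{-m}|B|=JL^{-m/2}.
\]
The energies $e_{T'}$ in the group therefore sum to $\lessapprox JL^{-m/2}$. Summing over $J$ gives \eqref{cordoba}.
\end{proof}

\section{Proof of (i) of Theorem \ref{main}}

In view of \eqref{nec}, it remains to exclude one line. For real $\alpha$ this is contained in \cite{NRS}.

\begin{proposition}
If $1<p<\infty$ and $\RE\alpha=1/p-m/2$, then \eqref{max} fails.
\end{proposition}

\begin{proof}
Put $z=\alpha+m/2$, so that $\RE z=1/p$. Let $f(x)=g(x_1)\varphi(x')$, where $g\in C_c^\infty(0,1/2)$ and $\varphi\in C_c^\infty(\R^m)$ equals $1$ for $|x'|\le3$. Let $1\le x_1\le2$, $|x'|\le1$ and $t=x_1$. Integrating out $y'$ when $\RE\alpha>0$, and continuing analytically, we find
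\[
\M_t^\alpha f(x)=\frac{\pi^{m/2}}{\Gamma(z)}\,t^{-z}\int w^{z-1}(2-w/t)^{z-1}g(w)\,dw .
\]
Take $g(w)=w^{-z}\vartheta(w)$, where $0\le\vartheta\le1$, $\vartheta=1$ on $[\delta,1/4]$, and $\vartheta$ is supported in $(\delta/2,1/2)$. The integral equals $2^{z-1}\log(1/\delta)+O(1)$, whereas $\|f\|_p\approx(\log(1/\delta))^{1/p}$. Let $\delta\to0$.
\end{proof}

\section{A tangency estimate for spheres}

For $z=(y,t)$ let $\Lambda_z=\{(y+t\om,\om):\om\in\Sm\}$ be the sphere of center $y$ and radius $t$, together with its normals. Define the quasi-distance
\[
d_L\big((x,\om),(x',\om')\big)=L^{-1/2}|x-x'|+L^{1/2}|\om-\om'|+|\om\cdot(x-x')|^{1/2}.
\]
Let $N_{L,K}(F)$ be the set of points at $d_L$-distance at most $2K$ from some $\Lambda_z$, $z\in F$. It contains $P_{L,K}(z)$ for each $z\in F$.

\begin{proposition}\label{tan}
There is $\eta=\eta(n)\in(0,1/100)$ such that the following holds for all large $L$. Let $F\subset\Rn\times[0,L]$ and $F'\subset\Rn\times[0,\infty)$ be finite. Assume that $|t-t'|\ge L^{1-\eta}$ whenever $(y,t)\in F$ and $(y',t')\in F'$, and that
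\[
\#\{(y,t)\in F:|y-y_0|\le L\}\le L^{11/10}\qquad\text{for all }y_0\in\Rn .
\]
Then
\[
\nu_L\big(N_{L,L^\eta}(F)\cap N_{L,L^\eta}(F')\big)\le L^{-\eta}\sum_{(y,t)\in F\cup F'}(L+t)^m .
\]
\end{proposition}

\begin{proof}
Dilate $x,y,t$ by $1/L$. Then $t\le1$ on $F$ and $|t-t'|\ge L^{-\eta}$. The two sets become $2\rho$-neighborhoods for $d=d_1$, where $\rho=L^{\eta-1/2}$. A $d$-ball of radius $\rho$ has measure about $\rho^{2m+2}$, and $\nu_L$ becomes comparable to $L^{m/2+n}dx\,d\om$.

Fix a unit lattice cube $Q\subset\Rn$. Let $\mathcal P$ be a maximal $\rho$-separated subset, for $d$, of the part of the intersection over $Q$. Let $F_Q$ and $F_Q'$ consist of those $z$ whose neighborhood meets $Q\times\Sm$. Each $(y,t)$ occurs for $O((1+t)^m)$ cubes. So it is enough to show
\begin{equation}\label{count}
\#\mathcal P\le L^{-(n+3)\eta}\rho^{-m}(\#F_Q+\#F'_Q).
\end{equation}
Assume that \eqref{count} fails. We shall contradict the bound $\#F_Q\lesssim L^{11/10}$.

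We write $H$ for Shannon entropy and $I$ for mutual information. Put $\Delta=\eta\log L$. Implicit constants depend only on $n$, and $L$ is so large that $\log\log L\le\Delta$. For dyadic $a$, $[X]_a$ denotes the dyadic cube of side $a$ containing $X$. We repeatedly use that $H(X|Y)\le\log M$ if $Y$ leaves at most $M$ possible values of $X$.

The set $\Lambda_z$ is a round $m$-sphere in $\R^{2n}$. On it $|\om\cdot(x-x')|=\frac12|x-x'||\om-\om'|$, so $d$ is comparable there to the Euclidean distance. This gives the following fact.
\begin{enumerate}
\item[(G)] Let $\rho\le a'\le a\le1$. The points of a Euclidean ball of radius $O(a)$ that are within $d$-distance $O(\rho)$ of $\Lambda_z$ can be covered by $O((a/a')^m)$ $d$-balls of radius $a'$.
\end{enumerate}

Choose $\zeta\in\mathcal P$ uniformly at random. Let $Z=(y,t)\in F_Q$ and $Z'\in F'_Q$ be functions of $\zeta$ such that $\zeta$ lies in the neighborhoods of $\Lambda_Z$ and $\Lambda_{Z'}$. Since \eqref{count} fails,
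\begin{equation}\label{def}
H(\zeta|Z),\ H(\zeta|Z')\ \ge\ m\log(1/\rho)-O(\Delta).
\end{equation}
Choose $\om=\om(\zeta)$ in a fixed maximal $\rho$-separated subset of $\Sm$ so that, with $x=y+t\om$, the point $(x,\om)$ is within $d$-distance $O(\rho)$ of $\zeta$. As $H(\zeta|Z,\om)=O(1)$,
\begin{equation}\label{def2}
H(\om|Z)\ge m\log(1/\rho)-O(\Delta).
\end{equation}
Put $s=x\cdot\om$ and $\Gamma_a=([x]_a,[s]_{a^2})$.

\smallskip
\emph{Step 1: tangential entropy.} We claim that, for dyadic $\rho\le a'\le a\le1$,
\begin{equation}\label{step1}
H([x]_{a'}\,|\,\Gamma_a,\om)\ge m\log(a/a')-O(\Delta).
\end{equation}
Partition $\Rn\times\Sm$ into cells comparable to $d$-balls of radius $a$. Let $B$ be the cell containing $(x,\om)$, and let $A=([x]_{a'},[\om]_{a'})$. For $Y\in\{Z,Z'\}$, (G) gives
\[
H(B|Y)\le m\log(1/a)+O(1),\qquad H(\zeta|A,Y)\le m\log(a'/\rho)+O(1).
\]
Together with \eqref{def}, these yield
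\begin{equation}\label{along}
H(A|B,Y)\ge H(\zeta|Y)-H(\zeta|A,Y)-H(B|Y)\ge m\log(a/a')-O(\Delta).
\end{equation}

Let $Z''=(y'',t'')$ have the conditional law of $Z'$ given $(A,B)$, and be conditionally independent of $Z$ given $(A,B)$. Both $\Lambda_Z$ and $\Lambda_{Z''}$ pass within $O(a')$ of $(x,\om)$. Hence
\[
(t-t'')\om=y''-y+O((1+t'')a').
\]
So $Z,Z''$ determine $\om$, and then $x$, up to $O(L^\eta a')$. Thus $H(A|Z,Z'')=O(\Delta)$. By conditional independence,
\[
H(A|B)\le I(A;Z,Z''|B)+O(\Delta)\le I(A;Z|B)+I(A;Z'|B)+O(\Delta).
\]
Since $I(A;Y|B)=H(A|B)-H(A|B,Y)$, \eqref{along} gives
\[
H(A|B)\ge2m\log(a/a')-O(\Delta).
\]
Next, by \eqref{def2} and (G),
\[
H(\om|A,B)\ge H(\om|Z)-H(A,B|Z)\ge m\log(a'/\rho)-O(\Delta),
\]
while $H(\om|B)\le m\log(a/\rho)+O(1)$. Therefore
\[
H(A|B,\om)=H(A|B)+H(\om|A,B)-H(\om|B)\ge m\log(a/a')-O(\Delta).
\]
Given $\om$, the variable $A$ is equivalent to $[x]_{a'}$, and $B$ and $\Gamma_a$ determine each other up to $O(1)$ choices. This proves \eqref{step1}.

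\smallskip
\emph{Step 2: normal entropy.} Let $\kappa$ be the least dyadic number with $\kappa^{100}\ge\rho$, and put $k=\log(1/\kappa)$. Let $\tau=[t]_{\kappa^4}$ and $g(a)=H(\tau|\Gamma_a,\om)$. Then $0\le g\le4k+O(1)$. For $a=\kappa^j$, $2\le j\le97$, we claim that
\begin{equation}\label{step2}
\Sigma_a:=H\big([s]_{a^2\kappa^2}\,\big|\,[x]_{a\kappa},[s]_{a^2},\om\big)\ge2k-g(a\kappa)+g(a\kappa^3)-O(\Delta).
\end{equation}
Put $\theta=a/\kappa\le\kappa$. Let $\om_1$ be a conditionally independent copy of $\om$ given $(Z,[\om]_\theta)$. By \eqref{def2},
\[
H(\om_1|Z,\om)=H(\om\,|\,Z,[\om]_\theta)\ge m\log(\theta/\rho)-O(\Delta).
\]
On the other hand, specifying first the dyadic size of $D=|\om_1-\om|+\rho\lesssim\theta$ shows that $H(\om_1|\om)\le m\,\mathbb E\log(D/\rho)+O(\Delta)$. Comparing the two bounds, we obtain
\begin{equation}\label{indep}
I(Z;\om_1|\om)=O(\Delta),\qquad\mathbb E\log(\theta/D)=O(\Delta).
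\end{equation}

Let $x_1=y+t\om_1$ and $s_1=x_1\cdot\om_1$. Then
\begin{equation}\label{move}
x_1=x+t(\om_1-\om),\qquad s_1=s+x\cdot(\om_1-\om)+\tfrac t2|\om_1-\om|^2 .
\end{equation}
Put $V=(\Gamma_{a\kappa},\tau,\om,\om_1)$. By \eqref{move}, $V$ determines $x_1$ up to $O(a\kappa)$ and $s_1$ up to $O(a^2)$. Since $(Z,\om_1)$ has the same law as $(Z,\om)$,
\[
\Sigma_a\ge H([s_1]_{a^2\kappa^2}|V)-O(1).
\]
We have $\kappa^4\theta^2=a^2\kappa^2$. So $V$ and $[s_1]_{a^2\kappa^2}$ determine both $x\cdot\om$ and $x\cdot(\om_1-\om)$ up to $O(a^2\kappa^2)$, by \eqref{move}. They also confine $x$ to a cube of side $a\kappa$. The vector $\om_1-\om$ is nearly orthogonal to $\om$, and $a^2\kappa^2=a\kappa^3\theta$, $\rho\le\theta\kappa^2$. Hence $O(\kappa^{-2(m-1)}\theta/D)$ values of $[x]_{a\kappa^3}$ remain possible. By \eqref{indep},
\[
H([x]_{a\kappa^3}|V)\le H([s_1]_{a^2\kappa^2}|V)+2(m-1)k+O(\Delta).
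\]
Finally, $x$, $\Gamma_{a\kappa}$ and $\tau$ are functions of $(Z,\om)$. Using \eqref{indep} and then \eqref{step1},
\begin{align*}
H([x]_{a\kappa^3}|V)&\ge H([x]_{a\kappa^3}|\Gamma_{a\kappa},\om)-I([x]_{a\kappa^3};\tau|\Gamma_{a\kappa},\om)-O(\Delta)\\
&\ge2mk-\big(g(a\kappa)-g(a\kappa^3)\big)-O(\Delta).
\end{align*}
The last three estimates give \eqref{step2}.

\smallskip
\emph{Step 3: summation.} By the chain rule, \eqref{step1} and \eqref{step2},
\begin{align*}
H(\Gamma_{a\kappa}|\om)-H(\Gamma_a|\om)&=H([x]_{a\kappa}|\Gamma_a,\om)+\Sigma_a\\
&\ge(m+2)k-g(a\kappa)+g(a\kappa^3)-O(\Delta).
\end{align*}
Sum over $a=\kappa^j$, $2\le j\le97$. The terms with $g$ telescope, and $m\ge1$, so
\[
\log\#F_Q\ge H(Z)\ge H(\Gamma_{\kappa^{98}}|\om)\ge(288-8)k-O(\Delta)=\big(\tfrac75-O(\eta)\big)\log L .
\]
For small $\eta$ this contradicts $\#F_Q\lesssim L^{11/10}$.
\end{proof}

\section{The endpoint estimate at one frequency}

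Let $\mathcal Q_k$ be the family of dyadic cubes of side $2^{-k}$ in $\Rn\times[2^{-k},\infty)$, and let $t_Q$ be the least value of $t$ on $Q$. The following is a dual form of the main inequality of \cite{HNS}, in a larger range.

\begin{proposition}\label{single}
Let $r$ be admissible, $r<p<\infty$, and let $\chi$ be smooth and supported in $\mathcal A$. Then
\[
\sum_{Q\in\mathcal Q_0}t_Q^m\sup_{(y,t)\in Q}\big|t^{-m/2}U(t)\chi(D)h(y)\big|^p\lesssim\|h\|_p^p .
\]
\end{proposition}

By \eqref{shell}, $t^{-m/2}U(t)\chi(D)$ is uniformly bounded on $L^\infty$. By real interpolation it is enough to prove the following restricted weak type bound. Let $|h|\le\one_X$ with $|X|<\infty$, and let $\lambda>0$ be small. Let $E\subset\Rn\times[1,\infty)$ be a finite $1$-separated set on which $|U(t)\chi(D)h(y)|>\lambda t^{m/2}$. We must show that, for every $\eps>0$,
\begin{equation}\label{weak}
w(E):=\sum_{(y,t)\in E}t^m\lesssim_\eps\lambda^{-r-\eps}|X| .
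\end{equation}
Take $\eta$ from Proposition~\ref{tan}, and fix a dyadic $L\approx\lambda^{-100q_n/\eta}$. The scales $R,R',\ell$ are dyadic, and $E_R=\{(y,t)\in E:R/2<t\le R\}$.

We first note that
\begin{equation}\label{small}
\lambda^rR^m\#E_R\lesssim_\eps R^\eps|X| .
\end{equation}
For $r=q_n$ this is Lemma~\ref{local} at scale $R$, with $b=cR^{-m/2}W_R\chi(D)h$. For $r=p_n$ it follows from \eqref{LS} by rescaling and Sobolev embedding on unit cubes. We use \eqref{small} for $R\le L^2$. In the three lemmas below, $R>L^2$.

\begin{lemma}\label{dens}
Let $L\le\ell\le R$, $y_0\in\Rn$, and let $I$ be an interval of length $\ell$. At most $\ell^{11/10}$ points of $E_R$ satisfy $|y-y_0|\le\ell$ and $t\in I$.
\end{lemma}

\begin{proof}
Let $t_0$ be the least time among these points. Put
\[
b=\one_{|x-y_0|\le3\ell}\,W_\ell U(t_0)\chi(D)h .
\]
Since $\chi(D)h=\chi(D)W_R^*W_Rh$, \eqref{sup} gives $|W_\ell U(t_0)\chi(D)h|\lesssim(R/\ell)^{m/2}$. By \eqref{tail} with $K=\ell^{1/4}$, we have $|U(t-t_0)W_\ell^*b(y)|\gtrsim\lambda R^{m/2}$ at the points in question.

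The part of $h$ on the shell $||x-y_0|-t_0|\le10\ell$ has squared $L^2$ norm $O(R^m\ell)$. By \eqref{shell} and \eqref{ker}, the rest of $h$ contributes $O(\ell^{-N}R^{m/2})$ to $b$. So $\|b\|^2\lesssim R^m\ell$. Lemma~\ref{local}, with exponent $q_n$ and applied to $cR^{-m/2}b$, bounds the number of points by $C_\eps\lambda^{-q_n}\ell^{1+\eps}$. This is at most $\ell^{11/10}$.
\end{proof}

Define
\[
\Omega_R=\bigcup_{z\in E_R}P_{R,1/\lambda}(z),\qquad b_R=\one_{\Omega_R}W_Rh,\qquad f_R=\chi(D)W_R^*b_R .
\]
Then $|b_R|\lesssim1$ and $\|f_R\|_2\lesssim\|b_R\|$. By \eqref{tail} and \eqref{sup},
\begin{gather}
|U(t)f_R(y)|\gtrsim\lambda R^{m/2}\qquad\text{for }(y,t)\in E_R,\label{big}\\
\|W_\ell U(t)f_R\|_\infty\lesssim(R/\ell)^{m/2}\qquad\text{for }1\le\ell\le R,\ |t|\le R.\label{bdd}
\end{gather}
The next lemma says that different ranges of radii use different wave packets.

\begin{lemma}\label{radii}
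We have $\sum_{R>L^2}\|b_R\|^2\lesssim|X|+L^{-\eta}w(E)$.
\end{lemma}

\begin{proof}
We may restrict $R$ to the even, or to the odd, powers of $2$. Let $N_R=N_{R,R^\eta}(\bigcup_{R'\ge4R}E_{R'})$. By Lemma~\ref{dens} and Proposition~\ref{tan},
\[
\|b_R\one_{N_R}\|^2\lesssim\nu_R(\Omega_R\cap N_R)\lesssim R^{-\eta}w(E).
\]
These terms have an acceptable sum. Put $b_R'=b_R\one_{N_R^c}$ and $g_R=W_R^*b_R'$. For $R'\ge4R$, \eqref{ker2} bounds $|\langle g_R,g_{R'}\rangle|$ by a constant times
\[
\int_{\Omega_{R'}}\int_{\substack{(x,\om)\notin N_R\\|\om-\om'|\le2R^{-1/2}}}\big(1+|\om'\cdot(x-x')|+R'^{-1/2}|x-x'|\big)^{-N}d\nu_R(x,\om)\,dx'\,d\om' .
\]
We claim that the base of this power exceeds $K=R^{\eta/2}$ on the domain of integration. Suppose not, and let $(x',\om')\in P_{R',1/\lambda}(y',t')$ with $(y',t')\in E_{R'}$. As $\lambda^{-2}\le K$,
\[
x=y'+t'\om'+v,\qquad|v|\le2KR'^{1/2},\quad|v\cdot\om'|\le2K .
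\]
Then $\om''=(x-y')/|x-y'|$ satisfies $|\om''-\om'|\lesssim KR'^{-1/2}$, and $||x-y'|-t'|\lesssim K^2$. So $(x,\om)$ is at $d_R$-distance $O(K)$ from $(y'+t'\om'',\om'')$. This puts $(x,\om)$ in $N_R$, a contradiction.

It follows that
\[
|\langle g_R,g_{R'}\rangle|\lesssim R^{-N}\nu_{R'}(\Omega_{R'})\lesssim R^{-N}\lambda^{-m-2}w(E_{R'}).
\]
The sum over all pairs is $O(L^{-1}w(E))$. Now $S=\sum_R\|b_R'\|^2$ equals $\langle h,\sum_Rg_R\rangle$. Hence $S^2\le|X|\,(S+CL^{-1}w(E))$, and so $S\lesssim|X|+L^{-1}w(E)$.
\end{proof}

Now fix $R$. Choose $\tau\in[0,R)$ so that at least half of the points of $E_R$ satisfy
\begin{equation}\label{sep}
\operatorname{dist}(t,\tau+\ell\mathbb Z)\ge\ell^{1-\eta}\qquad\text{for all dyadic }\ell\in[L,R].
\end{equation}
This is possible because, for random $\tau$, a given point violates \eqref{sep} with probability $O(L^{-\eta})$. Consider the intervals $I=[t_I,t_I+\ell)$ with $t_I\in\tau+\ell\mathbb Z$ that meet $(R/2,R]$. Let $E_I$ be the set of points of $E_R$ with $t\in I$ that satisfy \eqref{sep}. Put
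\[
Y_I=\bigcup_{(y,t)\in E_I}P_{\ell,\ell^\eta}(y,t-t_I),\qquad e(I)=\|\one_{Y_I}W_\ell U(t_I)f_R\|^2_{L^2(\nu_\ell)},
\]
and let $e(I)=0$ for all other intervals.

\begin{lemma}\label{times}
We have $\sum_{|I|=L}e(I)\le2\|f_R\|_2^2+CL^{-\eta}R^m\#E_R$.
\end{lemma}

\begin{proof}
Let $|I|=\ell\in[2L,R]$, and let $I_1,I_2$ be the halves of $I$. We show that
\begin{equation}\label{mono}
e(I_1)+e(I_2)\le e(I)+C\ell^{-\eta}R^m\#E_I .
\end{equation}
The coefficient of $e(I)$ is exactly $1$, so \eqref{mono} can be summed over all scales. At most two intervals of length $R$ occur, and each has $e(I)\le\|f_R\|_2^2$. The lemma follows.

To prove \eqref{mono}, put $K=\ell^\eta$, $F=W_\ell U(t_I)f_R$, $\sigma=t_{I_i}-t_I$ and
\[
\widetilde Y_i=\bigcup_{(y,t)\in E_{I_i}}P_{\ell,K}(y,t-t_I),\qquad i=1,2 .
\]
Then $Y_I=\widetilde Y_1\cup\widetilde Y_2$, and
\[
W_{\ell/2}U(t_{I_i})f_R=W_{\ell/2}U(\sigma)W_\ell^*F .
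\]
Suppose $(x',\om')\in P_{\ell/2,(\ell/2)^\eta}(y,t')$, where $(y,t)\in E_{I_i}$ and $t'=t-t_{I_i}$. Suppose also that $|\om-\om'|\le3\ell^{-1/2}$, and that $v=x-x'-\sigma\om$ satisfies $|\om\cdot v|+\ell^{-1/2}|v|\le K/10$. The vector
\[
x-y-(t-t_I)\om=(x'-y-t'\om')+v+t'(\om'-\om)
\]
has length at most $(2^{-1/2}K+K/10+2)\ell^{1/2}\le K\ell^{1/2}$. Its $\om$-component is at most $4^{-\eta}K^2+4K+3\le K^2$ in absolute value. So $(x,\om)\in\widetilde Y_i$.

By \eqref{ker2} and \eqref{bdd}, the part of $F$ outside $\widetilde Y_i$ therefore contributes $O(\ell^{-N}R^{m/2})$ on $Y_{I_i}$. As $W_{\ell/2}U(\sigma)W_\ell^*$ is a contraction,
\[
e(I_i)^{1/2}\le\|F\one_{\widetilde Y_i}\|+C\ell^{-N}(R^m\#E_I)^{1/2}.
\]
Also $\|F\one_{\widetilde Y_i}\|^2\lesssim K^{m+2}R^m\#E_I$, by \eqref{bdd}. Squaring and adding gives
\[
e(I_1)+e(I_2)\le e(I)+C(R/\ell)^m\nu_\ell(\widetilde Y_1\cap\widetilde Y_2)+C\ell^{-1}R^m\#E_I .
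\]
By \eqref{sep}, times in $E_{I_1}$ and $E_{I_2}$ differ by at least $\ell^{1-\eta}$. Lemma~\ref{dens} and Proposition~\ref{tan} now give $\nu_\ell(\widetilde Y_1\cap\widetilde Y_2)\lesssim\ell^{m-\eta}\#E_I$. This proves \eqref{mono}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{single}]
Let $R>L^2$ and $|I|=L$. Put $f=cR^{-m/2}U(t_I)f_R$ and $b=\one_{Y_I}W_Lf$. By \eqref{bdd} with $\ell=L$ and $\ell=L^2$, the hypotheses of Lemma~\ref{local} hold if $c$ is small. By \eqref{big} and \eqref{tail}, $|U(t-t_I)W_L^*b(y)|\gtrsim\lambda$ on $E_I$. Hence
\[
\lambda^r\#E_I\lesssim_\eps L^\eps R^{-m}e(I).
\]
Sum over $I$ by Lemma~\ref{times}, and over $R>L^2$ by Lemma~\ref{radii}. Adding \eqref{small} for $R\le L^2$, we obtain, after renaming $\eps$,
\[
\lambda^rw(E)\lesssim_\eps L^\eps\big(|X|+L^{-\eta}w(E)\big).
\]
For $\eps<\eta/2$ we have $L^{\eps-\eta}\lesssim\lambda^{50q_n}$, so the last term is absorbed when $\lambda$ is small. Since $L$ is comparable to a fixed power of $1/\lambda$, this is \eqref{weak}.
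\end{proof}

\section{Proof of (ii) and (iii) of Theorem \ref{main}}

Fix a smooth radial $\chi$ supported in $\mathcal A$ with $\sum_k\chi(2^{-k}\xi)=1$ for $\xi\ne0$. Let $a(t,\cdot)$, $t\ge1$, be a bounded family in $C^\infty(\{1/4\le|\xi|\le4\})$. For $t\ge2^{-k}$ let $T_t^k$ be the operator with multiplier
\[
(2^kt)^{-m/2}e^{\pm it|\xi|}\chi(2^{-k}\xi)\,a(2^kt,2^{-k}\xi),
\]
and put $T^k_t=0$ for $t<2^{-k}$. Expanding $\psi\,a(t,\cdot)$ in a Fourier series writes $T^0_t$ as a rapidly convergent sum of translates of $t^{-m/2}U(\pm t)\chi(D)$. So Proposition~\ref{single}, complex conjugation and scaling give, for admissible $r$ and $r<q<\infty$,
\begin{equation}\label{scaled}
\sum_{Q\in\mathcal Q_k}2^{-kn}(2^kt_Q)^m\sup_{(y,t)\in Q}|T^k_tf(y)|^q\lesssim\|f\|_q^q .
\end{equation}
As in Rogers and Seeger \cite{RS}, having \eqref{scaled} for an exponent below $p$ lets us sum the frequencies without loss.

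\begin{lemma}\label{sum}
Let $r$ be admissible, $r<p<\infty$ and $\gamma>1$. Let $\mu$ be a measure on $\Rn\times(0,\infty)$ with $\mu(Q)\le2^{-k\gamma}$ for all $k\in\mathbb Z$ and $Q\in\mathcal Q_k$. Put $u_k(y,t)=2^{k(\gamma-n)/p}(2^kt)^{m/p}|T_t^kf_k(y)|$. Then
\[
\int\Big(\sum_ku_k\Big)^pd\mu\lesssim\sum_k\|f_k\|_p^p .
\]
\end{lemma}

\begin{proof}
By \eqref{scaled} with $q=p$,
\begin{equation}\label{diag}
\int u_k^p\,d\mu\le\sum_{Q\in\mathcal Q_k}2^{-k\gamma}\sup_Qu_k^p\lesssim\|f_k\|_p^p .
\end{equation}
We claim that, for some $c>0$,
\begin{equation}\label{off}
\|u_ju_k\|_{L^{p/2}(\mu)}\lesssim2^{-c|j-k|}\|f_j\|_p\|f_k\|_p .
\end{equation}
By scaling we may take $j=0\le k$. Fix $q$ with $\max\{r,p/2\}<q<p$. For $B\in\mathcal Q_0$ put
\[
X_B(f)=\Big(\sum_{Q\in\mathcal Q_k,\ Q\subset B}\sup_Q|T^k_tf|^q\Big)^{1/q}.
\]
By \eqref{scaled}, $\sum_Bt_B^mX_B(f)^q\lesssim2^k\|f\|_q^q$.

By \eqref{shell}, up to an error $O(2^{-kN}\|f\|_\infty)$, the values of $T^k_tf$ on $B$ depend only on $f$ in a shell of measure $O(t_B^m)$. Applying the last bound to that part of $f$ gives $X_B(f)\lesssim2^{k/q}\|f\|_\infty$. By interpolation,
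\[
\sum_Bt_B^mX_B(f)^p\lesssim2^{kp/q}\|f\|_p^p .
\]
Consequently
\begin{align*}
\sum_B\Big(\int_Bu_k^q\,d\mu\Big)^{p/q}&\lesssim2^{-k\gamma p/q+k(\gamma-1)}\sum_Bt_B^mX_B(f_k)^p\\
&\lesssim2^{-k(\gamma-1)(p/q-1)}\|f_k\|_p^p .
\end{align*}
H\"older's inequality in $B$ and \eqref{diag} for $u_0$ now give
\[
\int u_0^{p-q}u_k^q\,d\mu\lesssim2^{-k(\gamma-1)(1-q/p)}\|f_0\|_p^{p-q}\|f_k\|_p^q .
\]
Since $q>p/2$, another use of H\"older's inequality and \eqref{diag} proves \eqref{off}.

Take an integer $M\ge p$, so that $(\sum u_k)^p\le(\sum u_k^{p/M})^M$. Expand the power and use H\"older's inequality, with \eqref{off} for the two extreme indices. This gives
\[
\int\Big(\sum_ku_k\Big)^pd\mu\lesssim\sum_{k_1\le\dots\le k_M}2^{-c(k_M-k_1)p/M}\prod_{i=1}^M\|f_{k_i}\|_p^{p/M}\lesssim\sum_k\|f_k\|_p^p .\qedhere
\]
\end{proof}

\begin{proof}[Proof of {\rm(ii)} and {\rm(iii)} of Theorem \ref{main}]
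Let $r$ be admissible, $r<p<\infty$ and $\RE\alpha\ge-m/p$. The multiplier $\sum_{2^kt<1}\chi(2^{-k}\xi)\sigma_\alpha(t\xi)$ is a bump function of $t\xi$, uniformly in $t$. Its contribution is dominated by the Hardy--Littlewood maximal function.

For the other terms use \eqref{hankel}. The families $a(t,\xi)=t^{m/2-m/p}a_\pm(t|\xi|)$ are bounded in $C^\infty$, because $\RE\alpha\ge-m/p$. So for $2^kt\ge1$, the function $\sigma_\alpha(tD)\chi(2^{-k}D)f$ is a sum of two terms $(2^kt)^{m/p}T^k_tf_k$, where $f_k=\psi(2^{-k}D)f$.

Let $t(y)>0$ be measurable, and let $\mu$ be the image of Lebesgue measure under $y\mapsto(y,t(y))$. Lemma~\ref{sum} applies with $\gamma=n$. Moreover $\sum_k\|f_k\|_p^p\lesssim\|f\|_p^p$, by interpolation between $p=2$ and $p=\infty$. Hence $\|\M^\alpha_{t(\cdot)}f\|_p\lesssim\|f\|_p$, uniformly in $t(\cdot)$, which is \eqref{max}.

It remains to treat $2\le p\le p_n$ and $\RE\alpha>1/p-m/2$ when \eqref{LS} holds. For $p=2$ this is Stein's theorem. For $p>2$, interpolating \eqref{LS} with the $L^2$ identity gives $\|U(t)f\|_{L^p(\Rn\times[1,2])}\lesssim\|f\|_{W^{s,p}}$ for all $s>0$. By \cite[Proposition 4.1]{LSSY}, such an estimate implies \eqref{max} for $\RE\alpha>\max\{-m/p,\ s-m/2+1/p\}$. Let $s\to0$.

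Finally, $q_n$ is admissible for every $n$ by \cite{BD}, and $p_2=4$ is admissible by \cite{GWZ}. This gives both (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Corollaries \ref{wave} and \ref{endLS}]
We have $u(\cdot,t)/t=c_n\M_t^{(3-n)/2}f$. The exponent $p=2(n-1)/(n-3)$ exceeds $q_n$ and satisfies $-m/p=(3-n)/2$, so Theorem~\ref{main}(ii) applies to it. Interpolation with Stein's $L^2$ bound gives the smaller exponents, and \eqref{nec} excludes the larger ones.

For Corollary~\ref{endLS}, apply Lemma~\ref{sum} with $a=1$, $\gamma=n+1$, Lebesgue measure on $\Rn\times[1,2]$, and $f_k=2^{ks}\psi(2^{-k}D)f$ for $k\ge0$. Then $u_k\approx|U(t)\chi(2^{-k}D)f|$ and $\sum_k\|f_k\|_p^p\lesssim\|f\|_{W^{s,p}}^p$. The low frequency part of $U(t)$ has a uniformly integrable kernel.
\end{proof}

\begin{remark}\rm
Proposition~\ref{single} also characterizes radial multipliers with compact support away from the origin, as in \cite{HNS}. Let $K(x)=K_0(|x|)$, with $\widehat K$ supported in $\{3/4\le|\xi|\le3/2\}$. Let $\chi_1$ be smooth, supported in $\mathcal A$ and equal to $1$ on that set. Then
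\[
K*f=c\int_0^\infty K_0(t)\,\M^0_t\chi_1(D)f\;t^m\,dt .
\]
By H\"older's inequality, \eqref{hankel} and Proposition~\ref{single}, $\|K*f\|_p\lesssim\|K\|_{p'}\|f\|_p$ for admissible $r$ and $r<p<\infty$. So, by duality, convolution with $K$ is bounded on $L^{p'}$ if and only if $K\in L^{p'}$. In the plane this covers the full conjectured range $1<p'<4/3$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Bo} J. Bourgain, Averages in the plane over convex curves and maximal operators, \emph{J. Analyse Math.} 47 (1986).
\bibitem{BD} J. Bourgain and C. Demeter, The proof of the $\ell^2$ decoupling conjecture, \emph{Ann. of Math.} 182 (2015).
\bibitem{Ca} A. Carbery, A remark on reverse Littlewood--Paley, restriction and Kakeya, preprint, 2015.
\bibitem{Cl} L. Cladek, Radial Fourier multipliers in $\R^3$ and $\R^4$, \emph{Anal. PDE} 11 (2018).
\bibitem{Co} A. C\'ordoba, Geometric Fourier analysis, \emph{Ann. Inst. Fourier} 32 (1982).
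\bibitem{GWZ} L. Guth, H. Wang and R. Zhang, A sharp square function estimate for the cone in $\R^3$, \emph{Ann. of Math.} 192 (2020).
\bibitem{HNS} Y. Heo, F. Nazarov and A. Seeger, Radial Fourier multipliers in high dimensions, \emph{Acta Math.} 206 (2011).
\bibitem{HS} M. Hochman and P. Shmerkin, Local entropy averages and projections of fractal measures, \emph{Ann. of Math.} 175 (2012).
\bibitem{Kim} J. Kim, A characterization of maximal operators associated with radial Fourier multipliers, arXiv:1501.07669.
\bibitem{LRS} S. Lee, K. Rogers and A. Seeger, Square functions and maximal operators associated with radial Fourier multipliers, arXiv:1207.6582.
\bibitem{LSSY} N. Liu, M. Shen, L. Song and L. Yan, $L^p$ bounds for Stein's spherical maximal operators, \emph{Math. Ann.} 390 (2024).
\bibitem{MO} D. Maldague and A. Ortiz, Tangency counting for well-spaced circles, arXiv:2504.14118.
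\bibitem{MYZ} C. Miao, J. Yang and J. Zheng, On local smoothing problems and Stein's maximal spherical means, \emph{Proc. Amer. Math. Soc.} 145 (2017).
\bibitem{MSS} G. Mockenhaupt, A. Seeger and C. Sogge, Wave front sets, local smoothing and Bourgain's circular maximal theorem, \emph{Ann. of Math.} 136 (1992).
\bibitem{NRS} A. Nowak, L. Roncal and T. Szarek, Endpoint estimates and optimality for the generalized spherical maximal operator on radial functions, arXiv:2201.00327.
\bibitem{OAI} OpenAI, manuscript on the Euclidean local smoothing conjecture, October 25, 2026, github.com/openai/math.
\bibitem{RS} K. Rogers and A. Seeger, Endpoint maximal and smoothing estimates for Schr\"odinger equations, \emph{J. Reine Angew. Math.} 640 (2010).
\bibitem{Ro} L. Roncal, Stein's generalized spherical maximal operator, arXiv:2611.05154.
\bibitem{Sm} H. Smith, A Hardy space for Fourier integral operators, \emph{J. Geom. Anal.} 8 (1998).
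\bibitem{St} E. M. Stein, Maximal functions. I. Spherical means, \emph{Proc. Nat. Acad. Sci. U.S.A.} 73 (1976).
\bibitem{St1} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
\bibitem{Tao} T. Tao, The Bochner--Riesz conjecture implies the restriction conjecture, \emph{Duke Math. J.} 96 (1999).
\bibitem{Te} F. Temur, The square function estimates for cones in arbitrary dimensions and elliptic quadrics, arXiv:2611.07085.
\bibitem{Wa} X. Wang, OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective, arXiv:2611.30274.
\bibitem{W} T. Wolff, Local smoothing type estimates on $L^p$ for large $p$, \emph{Geom. Funct. Anal.} 10 (2000).
\end{thebibliography}

\end{document}
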